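\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\def\Q{\mathbf{Q}}\def\Z{\mathbf{Z}}\def\C{\mathbf{C}}\def\F{\mathbf{F}}
\def\CO{\mathcal{O}}\def\CR{\mathcal{R}}\def\CL{\mathcal{L}}\def\CF{\mathcal{F}}
\def\TT{\mathbb{T}}\def\BT{\mathbf{T}}\def\BL{\mathbf{L}}\def\fm{\mathfrak{m}}
\def\GSp{\mathrm{GSp}}\def\Sp{\mathrm{Sp}}\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}
\def\ord{\mathrm{ord}}\def\imp{\mathrm{imp}}\def\Sel{\mathrm{Sel}}\def\Fr{\mathrm{Fr}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Cyclotomic exceptional zeros for modular abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the exceptional zero formula conjectured by Mazur--Tate--Teitelbaum
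and Greenberg for modular abelian surfaces over $\Q$, at semistable ordinary
primes $p\geq7$ with full residual image. When the zero is double the
$L$-invariant is a ratio of $2\times2$ determinants, and in this case we assume
that the cyclotomic Selmer group is cotorsion.
\end{abstract}

\section{Introduction}

\subsection{Exceptional zeros in regular weight}

Let $C/\Q$ be an elliptic curve with split multiplicative reduction at $p$ and
Tate period $q$. Its $p$-adic $L$-function vanishes at $s=1$ because of an Euler
factor. Mazur, Tate and Teitelbaum \cite{MTT} conjectured, and Greenberg and
Stevens \cite{GS} proved, that
$$L_p'(C,1)=\frac{\log_pq}{\ord_pq}\cdot\frac{L(C,1)}{\Omega_C}.$$
Greenberg \cite{Gre} extended the conjecture to ordinary motives. For an abelian
variety whose reduction has split toric rank $t$, it predicts a zero of order at
least $t$, and the $L$-invariant becomes a ratio of $t\times t$ determinants.
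The corresponding statement for Selmer groups was studied by Jones \cite{Jon}
and in \cite{Gre}.

For Hilbert modular forms the formula was obtained by Mok \cite{Mok1}, Spiess
\cite{Spi}, and Barrera, Dimitrov and Jorza \cite{BDJ}. For Siegel modular forms
of regular weight, Rosso \cite{Ros} computed $L$-invariants, and Liu and Rosso
\cite{LR} treated the standard $L$-function. In the Hilbert case a zero of higher
order comes from several primes, each contributing a simple zero, and the
$L$-invariant is a product.

\subsection{Exceptional zeros for abelian surfaces}

The first abelian varieties that do not come from $\GL_2$ are the surfaces $A/\Q$
with $\mathrm{End}_{\bar\Q}A=\Z$. They have irregular weight, so there are no
modular symbols for them. Moreover a single prime can contribute a double zero.
At good ordinary primes their $p$-adic $L$-functions were constructed by Loeffler,
Pilloni, Skinner and Zerbes \cite{LPSZ,LZ2}. As far as we know, no case of the
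exceptional zero conjecture has been proved for these $p$-adic $L$-functions.

We fix an abelian surface $A/\Q$ and a prime $p\geq7$, and assume the following.

$\bullet$ $A$ is modular. By this we mean that there is a globally generic
cuspidal representation $\pi_A$ of $\mathrm{PGSp}_4$ over $\Q$ whose local
parameters are those of $A$.

$\bullet$ The Galois group of $\Q$ acts on $A[p]$ through the whole of
$\GSp_4(\F_p)$.

$\bullet$ $A$ has semistable ordinary reduction at $p$, of split toric rank
$t\geq1$.

\noindent Boxer, Calegari, Gee and Pilloni \cite{BCGP2} proved modularity under
conditions at $2$ and $3$ only, so there are infinitely many such $A$.

Put $V=V_pA$. As a representation of $G_p=\mathrm{Gal}(\bar\Q_p/\Q_p)$, it is an
extension of an unramified plane $V^-$ by a plane $V^+$. Arithmetic Frobenius has
eigenvalues $1$ and $\beta$ on $V^-$, and $t=2$ if and only if $\beta=1$. The
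extension class gives a pairing of $t$-dimensional spaces
$$q:((V^+)^*(1))^{G_p}\times(V^-)^{G_p}\longrightarrow
H^1(G_p,\Q_p(1))=\Q_p^\times\widehat\otimes\Q_p .$$
Here $\ord_pq$ is the monodromy pairing, which is nondegenerate. The
$L$-invariant is
$$\CL(A)=\det(\log_pq)/\det(\ord_pq).$$
When $t=2$, $q$ is the $p$-adic period matrix of $A$.

Let $\Gamma=1+p\Z_p$ be the Galois group of the cyclotomic $\Z_p$-extension
$\Q_\infty$. The construction of \cite{LPSZ} extends to our bad prime.

\begin{thm}\label{A}
There are $\Omega\in\C^\times$ and a bounded measure $\mu_A$ on $\Gamma$ of total
mass zero such that, for every character $\rho$ of $\Gamma$ of conductor $p^m>1$,
with Gauss sum $G(\rho)$,
$$\int\rho\,d\mu_A=\beta^{-m}G(\rho)^2\,\frac{L(A,\rho^{-1},1)}{\Omega}\in\bar\Q.$$
\end{thm}

The measure is determined by $\Omega$. Put $L_p(A,s)=\int x^{s-1}d\mu_A(x)$.

\begin{thm}\label{B}
If $t=1$, then
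$$L_p'(A,1)=\CL(A)\cdot e_p\cdot\frac{L(A,1)}{\Omega}.$$
Here $e_p=(1-\beta^{-1})^2$ if the toric rank is $1$, and $e_p=2$ if it is $2$.
\end{thm}

\begin{thm}\label{C}
Suppose that $t=2$ and that $\Sel_{p^\infty}(A/\Q_\infty)$ is cotorsion over
$\Z_p[[\Gamma]]$. Then $\ord_{s=1}L_p(A,s)\geq2$, and
$$\frac12L_p''(A,1)=\frac{\det(\log_pq_{ij})}{\det(\ord_pq_{ij})}\cdot
\frac{L(A,1)}{\Omega}.$$
\end{thm}

The cotorsion hypothesis is conjectured to hold always, but we have not been
able to remove it. It holds if $\Sel_{p^\infty}(A/\Q)$ is finite and
$\CL(A)\neq0$ (Remark \ref{cotors}). Like the works that we quote, our results
depend on Arthur's classification for $\GSp_4$.

\subsection{Strategy}

The method of \cite{GS} needs a smooth family through the given form. No such
family is known for $A$. When $t=2$, the Frobenius eigenvalues on $V^-$ coincide,
and the functional equation does not determine the second derivative.

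We use congruences instead of a family. As in Deligne and Serre \cite{DS},
multiplication by the Hasse invariant relates weight $2$ modulo $p^n$ to a regular
weight. We apply it to the coherent cohomology classes that define the $p$-adic
$L$-function and its improved version. The latter comes from ordinary instead of
$p$-depleted Eisenstein series; this device is also used for $\GSp_4\times\GL_2$
by Gutierrez Terradillos, Omil-Pazos and Rivero \cite{GOR}. We obtain Hecke
modules $N_n$ of regular weight, with linear forms modulo $p^n$ that recover the
$L$-values of $A$. These forms need not lift to eigenforms. So every identity has
to be proved in $N_n$ itself, with denominators independent of $n$.

For $t=1$ the identity comes from the vanishing of central values, as in
\cite{GS}. For $t=2$ we divide by the determinant of a Selmer complex \cite{Nek}.
For this we use the theorem of Loeffler and Zerbes \cite{LZ1,LZ2} in regular weight
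only, where their deformability hypothesis is automatic. We show that the
determinant has an improved version too. Comparing the cocycles $\log$ and
$\ord$ then gives $\CL(A)$.

Section 2 is devoted to higher Hida theory and Section 3 to $p$-adic
$L$-functions. The modules $N_n$ are constructed in Section 4. Section 5 contains
the Galois cohomology, and Section 6 the proofs of Theorems \ref{B} and \ref{C}.

\subsection{Notations}

We identify $\C$ with $\bar\Q_p$. Let $\CO$ be the ring of integers of a
sufficiently large finite extension $E$ of $\Q_p$, and put
$\Lambda=\CO[[\Gamma]]$. For a measure $f$ on $\Gamma$ we write $f(\rho)$ for its
value at a character of finite order, and $f(s)$ for its value at $x\mapsto x^s$.
The cyclotomic character is $\varepsilon$. Galois groups act on $\Lambda$ by the
inverse of the tautological character. We put $G=\GSp_4$,
$H=\GL_2\times_{\GL_1}\GL_2\subset G$, and $h_j(X,Y)=\sum_{i=0}^jX^iY^{j-i}$.

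\section{Higher Hida theory}

\subsection{Ordinary cohomology}

A \emph{weight} is a pair $(a,b)$ which is either $(0,0)$ or consists of two
positive multiples of $2(p-1)$. In the second case we call it \emph{regular}. The
parameters of \cite{LPSZ,LZ2} are $(r_1,r_2)=(a+b-1,a-1)$, and $\pi_A$ has weight
$(0,0)$.

Fix a sufficiently divisible tame principal level $N$, and a toroidal
compactification of the Siegel threefold with boundary $D$. Let $X_n(p^m)$ be the
$\Z/p^n$-scheme classifying subgroups of the semi-abelian scheme that are \'etale
locally $\mu_{p^m}$, and put $X_n=X_n(p)$. Let $\omega$ be the determinant of the
Hodge bundle. Let $\CF_{a,b}$ be the tensor product of $\omega^{2-a}$ with the
sheaf of functions of weight $2a+b$ on the Igusa tower of embeddings of
$\mu_{p^\infty}$. Its cohomology carries the normalized Klingen operator $U$, with
ordinary projector $e$.

\begin{thm}[{\cite[Theorem 1.1]{Pil}, \cite[\S3]{LPSZ}}]\label{hida}
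The $\Z_p$-module $M=\varprojlim_n eH^1(X_n,\CF_{a,b}(-D))$ is finitely generated,
and $M/p^n=eH^1(X_n,\CF_{a,b}(-D))$. Restriction identifies $M[1/p]$ with the
ordinary part of the classical cuspidal $H^1$ of weight $(a+b+2,2-a)$ and Klingen
level $p$. If $(a,b)$ is regular, $M$ is torsion-free.
\end{thm}

Let $\TT$ be the $\CO$-algebra of spherical Hecke operators away from $Np$, and
let $\fm$ be its maximal ideal attached to $A[p]$. We put
$M_{a,b}=(M\otimes\CO)_\fm$.

\subsection{The boundary}

Ordinary Eisenstein series are not $p$-adic cusp forms, so we have to control the
boundary.

\begin{lem}\label{boundary}
There is $\delta\in\TT\setminus\fm$ acting locally nilpotently on all the groups
$H^i(X_n,\CF_{a,b}|_D)\otimes\CO$.
\end{lem}

\begin{proof}
Choose $c\in\F_p^\times$ with $c^4\neq1$. Among the $p^2+1$ elements
$\zeta\in\F_{p^4}$ with $\zeta^{p^2+1}=c$, choose one with $\zeta^{p-1}\neq\pm1$.
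The conjugates of $\zeta$ are the eigenvalues of an element of $G(\F_p)$ with
multiplier $c$, and their $(p-1)$-th powers are distinct. By Chebotarev's theorem
this element is the Frobenius on $A[p]$ of a prime $\ell\equiv1\bmod N$. Put
$\delta=\prod_{i\neq j}(\zeta_i^{p-1}-\zeta_j^{p-1})$, where the $\zeta_i$ are the
roots of the Hecke polynomial at $\ell$. Then $\delta\notin\fm$.

By d\'evissage and passage to the limit, it suffices to consider the cohomology
of $\omega^k$ on the boundary of $X_1(p^m)_{\bar\F_p}$. Take the direct limit over
all levels at $\ell$. Since $\ell^4\not\equiv1\bmod p$, the pro-order of
$G(\Z_\ell)$ is prime to $p$, so we recover our group by taking invariants.

Let $Z$ be the reduced locus of toric rank $2$, and $I_Z$ its ideal in the
boundary. It is enough to treat the sheaves $\omega^k|_Z$ and $I_Z\omega^k$. Sort
the boundary components by the position of the torus in the $\ell$-adic level
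structure. This shows that the cohomology of each sheaf is induced from a smooth
representation $W$ of $P(\Q_\ell)$, where $P$ is the Siegel, resp.\ Klingen,
parabolic. Consider the central element of its Levi subgroup
$$z=\mathrm{diag}(\ell,\ell,\ell^{-1},\ell^{-1}),\quad\text{resp.}\quad
z=\mathrm{diag}(\ell,1,1,\ell^{-1}).$$
As $z$ is rational and $z\equiv1\bmod N$, it acts on the boundary charts by pushing
out the Raynaud extension along multiplication by $\ell^{\pm1}$ on the torus.

In the Siegel case, $W$ is built from the cohomology of congruence subgroups of
$\GL_2(\Z)$ with coefficients in the fibre of $\omega^k$, and $z$ acts by a power
of $\ell$. In the Klingen case, $W$ is built from the cohomology of the line
bundles $R^if_*\CO\otimes\omega^k(-\mathrm{cusps})$, $i=0,1$. Here $f$ is a
semistable genus one fibration over an \'etale cover of an open subset of a
modular curve. The element $z^{(p-1)p^{m-1}}$ acts trivially on this cover and on
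these bundles, because $\ell^{(p-1)p^{m-1}}\equiv1\bmod p^m$.

In both cases $z^{p-1}$ has $p$-power order on $W$. As $z$ contracts the unipotent
radical of $P$, the latter acts trivially. So $\delta$ acts through its Satake
transform to the Levi subgroup. Up to a power of $\ell$, the element $z$
corresponds to a ratio $\zeta_i/\zeta_j$. Hence this transform is divisible
modulo $p$ by the nilpotent operator $z^{p-1}-1$.
\end{proof}

By the lemma, the cuspidal and the full $H^1$ agree after inverting $\delta$. So
the projection to $M_{a,b}/p^n$ extends uniquely to a $\TT$-linear map on
$H^1(X_n,\CF_{a,b})\otimes\CO$. On classical classes this is the projection to the
ordinary cuspidal part at $\fm$, since the boundary cohomology is also Eisenstein
in characteristic zero \cite[\S3.10]{BCGP1}.

Let $F$ be a $p$-adic modular form on $H$ whose two weights have sum $b+2$. It has
a pushforward to $H^1(X_n,\CF_{a,b})\otimes\CO$, defined by the Gysin map from the
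ordinary Igusa tower of $H$ \cite[\S4]{LPSZ}. We denote the resulting element of
$M_{a,b}$ by $[F]$.

\subsection{The Hasse invariant}

\begin{lem}\label{hasse}
If $2(p-1)p^n$ divides $a$ and $b$, there is a $\TT[U]$-linear map
$M_{a,b}/p^n\to M_{0,0}/p^n$. It sends $[F]$ to $[F']$ whenever
$F\equiv F'\bmod p^n$ on the Igusa tower of $H$.
\end{lem}

\begin{proof}
The $a/(p-1)$-th power of a local lift of the Hasse invariant is a well defined
section of $\omega^a$ modulo $p^n$. Since
$\CF_{a,b}\otimes\omega^a=\CF_{0,0}$ on $X_n$, we can multiply by it. This
commutes with $\TT$, whose normalizations in the two weights agree modulo $p^n$.

The isogeny defining $U$ acts on $\omega$ as $p$ times an isomorphism, and $U$ is
normalized by using this isomorphism. The isomorphism preserves the Hasse
invariant \cite[\S10]{Pil}, so it preserves our section modulo $p^n$. This gives
$U$-linearity. On the Igusa tower of $H$ the section is the canonical
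trivialization of $\omega^a$. The last assertion now follows from the projection
formula.
\end{proof}

\section{$p$-adic $L$-functions}

\subsection{Automorphic representations}

For regular $(a,b)$, the space $M_{a,b}\otimes\bar\Q_p$ is a direct sum of
contributions of cuspidal representations $\pi$ of general type
\cite[\S5]{LPSZ}. In weight $(0,0)$ we only consider $\pi=\pi_A$. We take $\pi$
unitary, and normalize its Hecke parameters $\alpha_\pi,\beta_\pi,\gamma_\pi,
\delta_\pi$ at $p$ as in \cite{LZ2}. They are integral, and both
$\alpha_\pi\delta_\pi$ and $\beta_\pi\gamma_\pi$ have valuation $2a+b+1$. If the
central character is trivial, the unit eigenvalue of $U$ is
$\alpha_\pi\beta_\pi/p^a$. We put
$$\xi_1=p^a/\alpha_\pi,\qquad \xi_2=p^a/\beta_\pi .$$
For $\pi_A$ we have $\{\xi_1,\xi_2\}=\{1,\beta^{-1}\}$.

Let $I_\pi$ be the representation induced from the irreducible spherical
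representation of the Klingen Levi subgroup attached to $\{\alpha_\pi,\beta_\pi\}$.
In regular weight, $\alpha_\pi$ and $\beta_\pi$ have valuation at most $a$, while
$\gamma_\pi$ and $\delta_\pi$ have valuation at least $a+b+1$. So $I_\pi$ is
irreducible, and $\pi_p=I_\pi$ is unramified. The representation $\pi_{A,p}$ is of
type IIa, Va or VIa. Its Klingen Jacquet module \cite[Table A.4]{RS1} shows that it
is the generic quotient of $I_{\pi_A}$, and that it contains the line of ordinary
Klingen vectors.

Put $s_0=(1-b)/2$. For $\rho$ of conductor $p^m>1$ we define
\begin{gather*}
\BL(\pi,\rho)=(\xi_1\xi_2)^mG(\rho)^2L(\pi\otimes\rho^{-1},s_0),\qquad
\BL(\pi,1)=(1-\xi_1)(1-\xi_2)\BL^\imp(\pi),\\
\BL^\imp(\pi)=(1-(p\xi_1)^{-1})^{-1}(1-(p\xi_2)^{-1})^{-1}L^{(p)}(\pi,s_0).
\end{gather*}
Here $L$ is the finite part of the spin $L$-function, and $L^{(p)}$ omits the
factor at $p$. For generic $\pi$ of regular weight, \cite[Theorem A]{LPSZ} gives a
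bounded measure $L_p(\pi)$ on $\Gamma$ with values $\BL(\pi,\rho)$. Its value at
$s=b/2$ is a multiple of $L(\pi,1/2)$.

\subsection{Eisenstein classes}

By Radziwi\l\l\ and Yang \cite[Theorem 1]{RY}, a unitary cuspidal representation
of $\GL_4$ over $\Q$ has twists of either parity, and of conductor prime to $p$,
with nonzero central value. We apply this to the twist of $A$ by the quadratic
character modulo $p$. We get an odd Dirichlet character $\chi$, whose $p$-part is
this quadratic character, such that $L(A,\chi^{-1},1)\neq0$.

Fix a pair $\Phi$ of Schwartz functions away from $p$. For a character $\rho$ of
$\Gamma$ of finite order, consider the Eisenstein series $E_1$ of weight $b+1$ and
$E_2$ of weight $1$ with Hecke eigenvalues
$$1+(\chi\rho)^{-1}(\ell)\ell^b\qquad\text{and}\qquad\rho(\ell)+\chi(\ell),$$
whose components away from $p$ are given by $\Phi$ \cite[\S7]{LPSZ}. We specify
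the components at $p$ by their Kirillov functions, normalized as in $q$-expansions.
Let $F_j(\rho)=E_1\boxtimes E_2$, where both Kirillov functions are the
characteristic function of $p^j\Z_p^\times$. For $\rho=1$, let $F^\imp$ be obtained
from the characteristic function of $\Z_p$. Thus $F^\imp$ is a product of two
ordinary Eisenstein series with $U_p$-eigenvalue $1$.

The $F_0(\rho)$ are the values of the $p$-depleted Eisenstein measure $F_0$ of
\cite[\S7]{LPSZ}. The measure $F_j$ is its image under the $j$-th power of
Frobenius. By their $q$-expansions, $F_j$ and $F^\imp$ depend $p$-adically
continuously on $b$, uniformly in $j$; the constant terms of $F^\imp$ come from
Kubota--Leopoldt $L$-functions away from the pole. We scale $\Phi$ so that these
forms are integral for $b$ near $0$. We obtain
$$[F_j]\in M_{a,b}\otimes\Lambda,\qquad [F^\imp]\in M_{a,b}.$$

By Serre duality, a vector $W$ of level $N$ in the prime-to-$p$ finite part of
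$\pi^\vee$ defines a linear form $\eta_W$ on $M_{a,b}\otimes\bar\Q_p$. It is an
eigenvector for $\TT[U]$. In regular weight these are all the linear forms on the
$\pi$-component.

\begin{prop}\label{zeta}
The form $\eta_W$ kills the classes above unless $\pi$ is globally generic with
trivial central character. In that case there is $z=z_{W,\Phi}\in
\Lambda\otimes\bar\Q_p$ such that, with $c_\pi=L(\pi\otimes\chi^{-1},s_0)$,
$$\eta_W([F_j])(\rho)=h_j(\xi_1,\xi_2)\,c_\pi z(\rho)\BL(\pi,\rho),\qquad
\eta_W([F^\imp])=c_\pi z(0)\BL^\imp(\pi).$$
As $W$, $\Phi$ and the level vary, the $z_{W,\Phi}$ generate the unit ideal.
\end{prop}

\begin{proof}
We combine the following results of \cite{LPSZ}.

(i) (\S\S4, 5, 9.) For classical $F$, the number $\eta_W([F])$ is, up to a nonzero
constant, the period on $H$ of $F$ against a cusp form in $\pi^\vee$. The component
at $p$ of this form is a translate of the ordinary Klingen vector of sufficiently
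deep level. The period vanishes for our $F$ if the central character is nontrivial.
Otherwise it unfolds to a split Bessel period. Such a period vanishes unless $\pi$
is generic (see \cite{RS2}), and then it is a product of local zeta integrals.

(ii) (\S8.) The archimedean integral is a nonzero constant, independent of $\rho$
and of the data at $p$. This remains true in weight $(0,0)$ \cite[\S3.3]{LZ2}.

(iii) (\S8.) At $\ell\neq p$, the integral divided by the local factors of
$\pi\otimes\rho^{-1}$ and $\pi\otimes\chi^{-1}$ is a Laurent polynomial in
$\rho(\ell)$. It equals $1$ for unramified data, and these polynomials generate
the unit ideal.

(iv) (\S8; compare \cite[\S5]{Loe}.) At $p$, the integral is a nonzero constant
times the product of two inverse $\gamma$-factors and a torus integral. The
$\gamma$-factors are those of the parameter $\{\alpha_\pi,\beta_\pi\}$ twisted by
$\rho^{-1}$ and by $\chi^{-1}$. For $\Z_p^\times$-invariant Kirillov functions
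$w_1,w_2$, the torus integral is $\sum_{j\geq0}h_j(\xi_1,\xi_2)w_1(p^j)w_2(p^j)$.

The identity (iv) is computed with the Whittaker functional of $I_\pi$. Both sides
are rational functions of the Satake parameters and of unramified twists of the
Eisenstein characters. So it also holds for $I_{\pi_A}$, whose Whittaker
functional factors through the generic quotient $\pi_{A,p}$.

The factor at $\chi$ is a nonzero constant, since $\chi$ is ramified at $p$. The
factor at $\rho$ turns $L^{(p)}(\pi\otimes\rho^{-1},s_0)$ into $\BL(\pi,\rho)$. For
$F^\imp$ the torus integral is $(1-\xi_1)^{-1}(1-\xi_2)^{-1}$. We cancel it against
the factor at $\rho=1$ before specializing the parameters, and obtain
$\BL^\imp(\pi)$. Finally $z$ is the product of the polynomials in (iii) and the
constants.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
We have $c_{\pi_A}\neq0$. So a linear combination over $\Lambda\otimes\bar\Q_p$ of
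the measures $\eta_W([F_0])$ has the values $\BL(\pi_A,\rho)$. These become
algebraic after division by one period $\Omega$ \cite[\S3.1]{LZ2}.
\end{proof}

We now fix $W$ and $\Phi$ for $\pi_A$ with $z(0)\neq0$, and scale $\eta=\eta_W$ so
that it maps $M_{0,0}$ to $\CO$. Put $L_A=\eta([F_0])$ and
$L_A^\imp=\eta([F^\imp])$. Then $L_A(0)=0$, and $L_A$ is a nonzero multiple of
$z\mu_A$. Inserting the Euler factor of $A$ at $p$, we see that Theorems \ref{B}
and \ref{C} amount to
\begin{align}
L_A(s)&=\CL(A)(1-\beta^{-1})L_A^\imp\,s+O(s^2)&&(t=1),\label{goal1}\\
L_A(s)&=\CL(A)L_A^\imp\,s^2+O(s^3)&&(t=2).\label{goal2}
\end{align}

\section{Congruences with regular weight}

\subsection{Galois representations}

Let $G_S$ be the Galois group of the maximal extension of $\Q$ unramified outside
$Np\infty$. Let $\CR$ be the $\CO$-algebra classifying deformations of the
$G_S$-module $A[p]$ that have a $G_p$-stable direct summand lifting the
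multiplicative part. Choose an element of inertia at $p$ on which
$\varepsilon\not\equiv1\bmod p$. Its characteristic polynomial splits into two
coprime quadratic factors, and the summand is the kernel of one of them. So $\CR$
is a quotient of the universal deformation ring, and it is topologically generated
by traces of Frobenius elements \cite{Car}. We write
$$0\to\BT^+\to\BT\to\BT^-\to0$$
for the universal object, and $r\mapsto r(A)$ for the point given by $T_pA$.

Let $\pi$ be generic of regular weight $(a,b)$, with trivial central character. Let
$V_\pi$ be the representation denoted by $V_p(\pi)^*(-a)$ in \cite{LZ2}. It is
symplectic with multiplier $\varepsilon^{b+1}$, and it satisfies local-global
compatibility \cite{Mok2}. Suppose that $\pi$ is Borel-ordinary, that is,
$\alpha_\pi$ is a unit. By \cite{Urb}, $V_\pi$ is then an extension of a plane
$V_\pi^-$ by a plane $V_\pi^+$, and
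\begin{equation}\label{shape}
\begin{gathered}
(V_\pi^+)^*(1)\cong V_\pi^-(-b),\\
V_\pi^-\text{ contains an unramified line with Frobenius }\xi_2^{-1}.
\end{gathered}
\end{equation}
Inertia acts on the quotient of $V_\pi^-$ by this line through $\varepsilon^{-a}$.
We have $\xi_2\neq1$, because its complex absolute value is $p^{-(b+1)/2}$.

\subsection{The modules $N_n$}

Choose regular weights $(a_n,b_n)$, divisible by $2(p-1)p^n$, such that $F_j$ and
$F^\imp$ are congruent modulo $p^n$ to the corresponding forms for $b=0$. Let $y$
be a variable.

\begin{prop}\label{modules}
There are $\CR[y]$-modules $N_n$, finite and free over $\CO$, elements
$L_n\in N_n\otimes\Lambda$ and $L_n^\imp\in N_n$, and linear maps
$\eta_n:N_n\to\CO/p^n$ with the following properties.
\begin{enumerate}
\item $N_n\otimes\bar\Q_p$ is a sum of eigenspaces for a set $\Sigma_n$ of points
of $\CR[y]$, whose cardinality is bounded independently of $n$. Each
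$x\in\Sigma_n$ comes from a Borel-ordinary $\pi_x$ as above, of weight $(a_n,b_n)$,
and $x(y)=\xi_2^{-1}$. The $x$-component of $L_n$ is divisible by $L_p(\pi_x)$
after inverting $p$.
\item $yL_n(0)=(y-1)L_n^\imp$.
\item $\eta_n(rm)=r(A)\eta_n(m)$ and $\eta_n((y-1)(y-\beta)m)=0$ for $r\in\CR$,
$m\in N_n$.
\item $\eta_n(L_n)=L_A$, $\ \eta_n(yL_n)=0$, and
$\eta_n(L_n^\imp)=\eta_n(yL_n^\imp)=L_A^\imp$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $M=M_{a_n,b_n}$, which is torsion-free. Let $u$ and $v$ act on the generic
components of $M[1/p]$ with trivial central character by $\xi_1+\xi_2$ and
$\xi_1\xi_2=p^{a_n}U^{-1}$. These operators commute with Galois conjugation of
$\pi$, so they are defined over $E$. By Proposition \ref{zeta},
\begin{equation}\label{rel}
[F_j]=h_j(\xi_1,\xi_2)[F_0],\qquad [F_0](0)=(1-u+v)[F^\imp].
\end{equation}
Let $N'$ be the $\TT[U^{\pm1},u]$-module generated by $[F^\imp]$ and the
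coefficients of $[F_0]$. The difference $h_j-u^j$ is $v$ times a polynomial in
$u,v$ of degree less than $j$ in $u$. Induction on $j$ in (\ref{rel}) shows that
$N'\subset M$ and that $u^j[F_0]\equiv[F_j]\bmod p^nM\otimes\Lambda$.

Let $\eta_n$ be the composite of $\eta$ with the map of Lemma \ref{hasse}. By
Proposition \ref{zeta} for $\pi_A$,
\begin{equation}\label{moments}
\eta_n(u^j[F_0])=h_j(1,\beta^{-1})L_A,\qquad \eta_n(u^j[F^\imp])=L_A^\imp .
\end{equation}
The second formula uses (\ref{rel}) and $L_A(0)=0$. Both sequences satisfy the
recurrence with characteristic roots $1,\beta^{-1}$. Hence $\eta_n$ kills
$(u-1)(u-\beta^{-1})N'$. So it factors through the direct summand $N_n$ of $N'$ on
which $u$ is invertible.

On $N_n$, Hensel's lemma factors $X^2-uX+v$ as $(X-\xi_1)(X-\xi_2)$, with operators
$\xi_1\equiv0$ and $\xi_2\equiv u$ modulo $p^n$. Let $y$ act by $\xi_2^{-1}$. Let
$L_n$ and $L_n^\imp$ be the projections of $[F_0]$ and $(1-\xi_1)[F^\imp]$. Then
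(2) follows from (\ref{rel}). Under $\eta_n$ we may replace $y$ by
$u^{-1}$, and hence by $1+\beta-\beta u$. So (\ref{moments}) gives (4) and the
second part of (3).

The representations occurring in $N_n$ are Borel-ordinary. They contribute to the
ordinary Betti cohomology at Iwahori level, whose dimension is bounded
independently of the weight \cite{TU}. The image of $\TT$ in $\mathrm{End}(N_n)$ is
reduced and local, and by \cite{Car} the $V_{\pi_x}$ come from one representation
over it. The summand cut out by inertia as above is $G_p$-stable, since it is so
at every point. Thus $\CR$ acts on $N_n$. The first part of (3) holds for traces
of Frobenius elements by Lemma \ref{hasse}, hence for all $r$. The divisibility in
(1) is Proposition \ref{zeta}.
\end{proof}

The points of $\Sigma_n$ have bounded degree over $E$, so after enlarging $E$ they
all take values in $\CO$. By compactness we may pass to a subsequence along which
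$\Sigma_n=\{x_{n,1},\dots,x_{n,k}\}$ and each $x_{n,i}$ converges to a point $x_i$.
Let $x_A$ be the point of $\CR[y]$ given by $A$ and $y=1$. We call $x_{n,i}$
\emph{near} if $x_i=x_A$.

For every other $i$ choose $f_i\in\CR[y]$ with $x_i(f_i)\neq x_A(f_i)$, and put
$$g_n=\prod_i\bigl(f_i-x_{n,i}(f_i)\bigr).$$
Then $g_nN_n$ is supported on the near points, and $x_A(g_n)$ tends to some
$g\neq0$. If $t=2$ we take $f_i\in\CR$. This is possible because $x_i(y)$ is an
eigenvalue of Frobenius on $\BT^-$, so $x_A$ is the only possible limit over $A$.

\section{$L$-invariants and Galois cohomology}

\subsection{Local cocycles}

Fix an arithmetic Frobenius $\varphi\in G_p$ with $\varepsilon(\varphi)=1$.

\begin{lem}\label{cocycles}
There is an element $\sigma$ of the inertia group with the following property.
Let $X$ be a finite free module over a complete Noetherian local $\CO$-algebra with
finite residue field, with a continuous action of $G_p$. Suppose that its residual
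constituents are unramified, with Frobenius in $\{1,\beta,\beta^2\}$. Then
$H^2(G_p,X)=0$, and evaluation at $(\varphi,\sigma)$ is an isomorphism
$Z^1(G_p,X)\cong X^2$.
\end{lem}

\begin{proof}
For each of the three characters modulo $p$, local duality gives $H^2=0$, and the
Euler characteristic formula gives $\dim Z^1=2$. The unramified cocycles form a
line, on which evaluation at $\varphi$ is bijective. So the restrictions of
cocycles to inertia are the multiples of one nonzero homomorphism. Three subgroups
of index $p$ do not cover the inertia group, and we take $\sigma$ outside the three
kernels. The general case follows by d\'evissage, since $H^2=0$ makes $Z^1$ exact.
\end{proof}

Let $o:G_p\to\Z_p$ be the unramified homomorphism with $o(\varphi)=1$. By local
class field theory, with one choice of sign for the invariant map,
\begin{equation}\label{cft}
q\cup o=\ord_pq,\qquad q\cup\log_p\varepsilon=-\log_pq .
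\end{equation}

\begin{lem}\label{rankone}
Let $t=1$. There are $c_1,c_2\in\CR[y]$ such that
$(y^2-1)c_1=(1-\varepsilon(\sigma)^{-b_n})c_2$ on $N_n$ for all $n$. At the point
$x_A$ they satisfy $c_1\neq0$ and $c_2\log_p\varepsilon(\sigma)=-\CL(A)c_1$.
\end{lem}

\begin{proof}
Put $Y=(\BT^+)^*(1)\otimes\BT^-$. Cup product with the extension class of $\BT$ is
a linear form $Q$ on $Z^1(G_p,Y)=Y^2$ that kills coboundaries. Choose $v_0\in Y$
specializing at $A$ to a nonzero product of invariant vectors. Put
$$y'=\mathrm{tr}(\varphi|\BT^-)-y,\qquad
v_1=\bigl((\varphi-y')\otimes(\varphi-y')\bigr)v_0,$$
and let $c_1=Q(v_1,0)$, $c_2=Q(0,v_1)$. At a point of $\Sigma_n$, (\ref{shape})
shows that $\varphi v_1=y^2v_1$ and $\sigma v_1=\varepsilon(\sigma)^{-b_n}v_1$.
Applying $Q$ to the coboundary of $v_1$ gives the relation. At $x_A$ we have
$v_1=(1-\beta)^2v_0$, and the last assertion is (\ref{cft}).
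\end{proof}

\subsection{The Selmer determinant}

In this subsection $t=2$. For a point $x$ of $\CR$, with representation $T_x$, let
$\widetilde H^2_S(x)$ be the $H^2$ of
$$\mathrm{Cone}\bigl(R\Gamma(G_S,T_x\otimes\Lambda)\to
R\Gamma(G_p,T_x^-\otimes\Lambda)\bigr)[-1].$$

\begin{prop}\label{det}
There are $\Delta\in\CR[[\Gamma]]$, $\lambda\in\CR[y]$ and $d\in\CO$ such that:
\begin{enumerate}
\item $\Delta_x$ generates the Fitting ideal of $\widetilde H^2_S(x)$ for every
point $x$;
\item $\Delta(0)=(y-1)\lambda$ on $N_n$, and the specialization of $\lambda$ at $A$
is $d(1-y)$;
\item $\Delta_A(s)=d\,\CL(A)s^2+O(s^3)$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $A[p]$ has no invariants, $R\Gamma(G_S,\BT\widehat\otimes\Lambda)$ is
represented by a complex $\kappa:P^1\to P^2$ of finite free modules in degrees $1$
and $2$. By the global Euler characteristic formula,
$\mathrm{rk}\,P^1=\mathrm{rk}\,P^2+2$. Put $X=\BT^-\widehat\otimes\Lambda$, and let
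$e_1,e_2$ be a basis of $\BT^-$. By Lemma \ref{cocycles}, $R\Gamma(G_p,X)$ is
represented by
$$\partial:X\to X^2,\qquad\partial m=((\varphi-1)m,(\sigma-1)m).$$
Let $f:P^1\to X^2$ represent the restriction map. For $z_1,z_2\in X^2$, let
$w(z_1,z_2)$ be the determinant of
$$\CR[[\Gamma]]^2\oplus P^1\to X^2\oplus P^2,\qquad
(r_1,r_2,m)\mapsto(r_1z_1+r_2z_2+f(m),\kappa(m)).$$
This is an alternating bilinear form. Put $\Delta=w(\partial e_1,\partial e_2)$.
The construction commutes with specialization, which gives (1).

Now specialize to $s=0$. Put $i(m)=(m,0)$ and $\partial'=\partial-(y-1)i$. Define
$$\lambda=w(\partial'e_1,ie_2)+w(ie_1,\partial'e_2)+(y-1)w(ie_1,ie_2).$$
Then $\Delta(0)=(y-1)\lambda+w(\partial'e_1,\partial'e_2)$. At a point of
$\Sigma_n$ the map $\partial'$ kills the line in (\ref{shape}), so the last term
vanishes. At $A$ we have $\partial=0$, so $\partial'=(1-y)i$. This proves (2), with
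$d$ the value of $w(ie_1,ie_2)$ at $A$.

Let $w_0$ be the specialization of $w$ at $A$ and $s=0$. It is a form on the
$4$-dimensional space $H^1(G_p,V^-)=\mathrm{Hom}(G_p,V^-)$. The connecting map
$\theta$ to the plane $H^2(G_p,V^+)$ is cup product with $q$, and it is surjective.
We claim that $w_0(z_1,z_2)$ is a constant multiple of
$\det(\theta z_1,\theta z_2)$. We may assume $w_0\neq0$. Then $\kappa$ is
surjective over $E$, and $f$ maps its kernel $H^1(G_S,V)$ isomorphically onto a
plane, which is the radical of $w_0$. These classes come from $H^1(G_p,V)$, so the
plane is $\ker\theta$. The claim follows.

At $A$ we have $ie_j=o\cdot e_j$ and
$\partial e_j=-s\log_p\varepsilon\cdot e_j+O(s^2)$. So (3) follows from the claim
and (\ref{cft}).
\end{proof}

\begin{rem}\label{cotors}
By global duality \cite{Nek} and the description of the local Kummer maps in
\cite{CG}, the rank of $\widetilde H^2_S(A)$ is the corank of
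$\Sel_{p^\infty}(A/\Q_\infty)$. So the hypothesis of Theorem \ref{C} says that
$\Delta_A\neq0$. If $\Sel_{p^\infty}(A/\Q)$ is finite, then $H^1(G_S,V)$ injects
into $\ker\theta$. In that case $w_0\neq0$ and $d\neq0$, so $\CL(A)\neq0$ implies
$\Delta_A\neq0$.
\end{rem}

We need the inclusion in the main conjecture that accompanies
\cite[Theorem B]{LZ2}. In level one it is \cite[Theorem C]{LZ1}.

\begin{thm}[Loeffler--Zerbes]\label{LZ}
Let $\pi$ be globally generic of regular weight, unramified and Borel-ordinary at
$p$. Suppose that all Dirichlet twists of its Galois representation satisfy the big
image conditions of \cite[\S3.5]{MR}. Consider the Selmer complex of
$V_\pi\otimes\Lambda$, with local condition $V_\pi^+$ at $p$ and unramified
conditions elsewhere. Its $H^2$ is torsion, and its characteristic ideal divides
$L_p(\pi)$ in $\Lambda[1/p]$.
\end{thm}

\begin{lem}\label{divide}
There are $P_n\in\Lambda$ such that $\Delta_x$ divides $P_nL_p(\pi_x)$ in
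$\Lambda[1/p]$ for every near point $x\in\Sigma_n$. Along a subsequence they
converge to some $P$ with $P(0)\neq0$.
\end{lem}

\begin{proof}
We first check the big image conditions. The image $\mathcal G\subset\Sp_4(\CO)$
of $\mathrm{Gal}(\bar\Q/\Q^{\mathrm{ab}})$ on $T_x$ reduces onto $\Sp_4(\F_p)$,
with pro-$p$ kernel. So involutions lift. In particular $-1\in\mathcal G$, which
gives the required vanishing of $H^1$.

It remains to find $\tau\in\mathcal G$ with $T_x/(\tau-1)T_x$ free of rank one.
Lift $\mathrm{diag}(1,-1,-1,1)$ to an involution $\iota$, with eigenspaces $T_1$
and $T_{-1}$. Its centralizer in $\mathcal G$ reduces onto $\SL_2(\F_p)^2$. For
$p\geq7$, a closed subgroup of $\SL_2(\CO)$ with residual image $\SL_2(\F_p)$
contains a conjugate of $\SL_2(\Z_p)$ \cite{Man}. So some $\tau$ in the centralizer
is unipotent and residually nontrivial on $T_1$. After replacing $\tau$ by
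$\tau\iota$ if necessary, $\tau-1$ is invertible on $T_{-1}$. This $\tau$ has the
required property.

Removing the unramified condition at $\ell\mid N$ enlarges $H^2$ by at most
$H^2(\Q_\ell,T_x\otimes\Lambda)$. Up to a power of $p$, this module has
characteristic element $\det(1-\ell^{-1}\Fr_\ell\mid T_{x,\ell}\otimes\Lambda)$,
where $T_{x,\ell}$ is the largest torsion-free quotient of $T_x$ unramified at
$\ell$. Let $P_n$ be the product of these elements over $\ell\mid N$ and the near
points. Theorem \ref{LZ} gives the divisibility. Along a subsequence, each
$T_{x,\ell}$ converges to an unramified quotient of $T_pA\otimes\CO$. Since
$A^\vee(\Q_\ell)$ has finite torsion, $\Fr_\ell$ does not have the eigenvalue $\ell$
on such a quotient. Hence $P(0)\neq0$.
\end{proof}

\section{Exceptional zero formula}

\subsection{Split toric rank one}

Let $\epsilon(\cdot)$ denote the global root number.

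\begin{lem}\label{sign}
If $x\in\Sigma_n$ is near and $n$ is large, then
$\epsilon(\pi_x)=(-1)^t\epsilon(A)$.
\end{lem}

\begin{proof}
Both archimedean root numbers are $1$, since $a_n+b_n$ is even. At $p$ they are $1$
and $(-1)^t$. Let $\ell\mid N$. The representations $V_n=V_{\pi_x}(-b_n/2)$ are
symplectic with multiplier $\varepsilon$, and they converge to $V$. The root number
of $V_n$ at $\ell$ is a sign. It equals Deligne's constant $\varepsilon_0(V_n)$
divided by $\det(-\Fr_\ell^{-1}|V_n^{I_\ell})$. Modulo the maximal ideal of $\CO$,
$\varepsilon_0$ depends only on the residual representation \cite[\S6]{Del}. So it
suffices to show that $V_n^{I_\ell}$ converges to $V^{I_\ell}$, that is, that the
two spaces have the same dimension for large $n$.

The eigenvalues of inertia are roots of unity of bounded degree. So the largest
subspace of $V_n$ on which inertia is unipotent converges to that of $V$, together
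with its monodromy operator. In the limit this subspace is a sum of three parts, on
which the eigenvalues of Frobenius have absolute values $1$, $\ell^{1/2}$ and
$\ell$. The monodromy maps the first part isomorphically onto the third.

This decomposition persists for large $n$, and the monodromy remains injective on
the first part. It multiplies Frobenius eigenvalues by $\ell$, so it kills the
other two parts. Thus its kernel has constant dimension.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $N_0$ be the prime-to-$p$ conductor of $A$. The functional equations of the
twists of $A$, together with Theorem \ref{A}, give
$$\mu_A(s)=-\epsilon(A)\langle N_0\rangle^{-s}\mu_A(-s).$$
If $\epsilon(A)=-1$, then $\mu_A(0)=0$ implies $\mu_A'(0)=0$. Also $L(A,1)=0$, so
both sides of the formula vanish.

Suppose that $\epsilon(A)=1$, and write $b=b_n$. By Lemma \ref{sign},
$L_p(\pi_x)$ vanishes at $b/2$ for all near points $x$. Hence $g_nL_n(b/2)=0$, and
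$$g_nL_n(0)\equiv-\tfrac b2\,g_nL_n'(0)\pmod{b^2N_n}.$$
We multiply by $y(y+1)c_1$. By Proposition \ref{modules}(2) and Lemma
\ref{rankone}, the left side becomes
$(1-\varepsilon(\sigma)^{-b})c_2g_nL_n^\imp$. As $N_n$ is torsion-free, we can
divide by $b$:
$$\log_p\varepsilon(\sigma)\,c_2g_nL_n^\imp\equiv
-\tfrac12y(y+1)c_1g_nL_n'(0)\pmod{p^nN_n}.$$
Now apply the linear form $m\mapsto\eta_n((y-\beta)m)$. By Proposition
\ref{modules}, the ring $\CR[y]$ acts on this form through $x_A$. The form sends
$L_n$ to $-\beta L_A$, and $L_n^\imp$ to $(1-\beta)L_A^\imp$. Let $n\to\infty$, and
cancel the nonzero factor $g\,x_A(c_1)$. We obtain
$$\CL(A)(\beta-1)L_A^\imp=\beta L_A'(0),$$
which is (\ref{goal1}).
\end{proof}

\subsection{Split toric rank two}

\begin{proof}[Proof of Theorem \ref{C}]
Let $N_n^\circ\subset N_n$ be the submodule of elements supported on the near
points. By Proposition \ref{modules}(1) and Lemma \ref{divide},
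$$g_nP_nL_n=\Delta m_n'\qquad\text{for some }m_n'\in N_n^\circ\otimes\Lambda[1/p].$$
We first bound the denominators of $m_n'$. Let $J_n\in\Lambda$ be the product of
the $\Delta_x$ over the near points. The element $\prod_x(\Delta-\Delta_x)$ kills
$N_n^\circ\otimes\Lambda$. So $J_n$ acts on this module as a multiple of $\Delta$
in $\CR[[\Gamma]]$, and $J_nm_n'$ is integral. The $J_n$ converge to a power of
$\Delta_A$, which is nonzero by Remark \ref{cotors}. Therefore their
$\mu$-invariants are bounded for large $n$. By Gauss's lemma there is a constant
$c$ such that $m_n=p^cm_n'$ is integral. Thus
\begin{equation}\label{main}
p^cg_nP_nL_n=\Delta m_n\qquad\text{in }N_n\otimes\Lambda .
\end{equation}
Evaluate (\ref{main}) at $s=0$ and multiply by $y$. By Propositions
\ref{modules}(2) and \ref{det}(2), both sides contain the factor $y-1$. This
operator is injective on $N_n$, since $\xi_2\neq1$ at every point. Hence
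\begin{equation}\label{improved}
p^cg_nP_n(0)L_n^\imp=y\lambda\,m_n(0).
\end{equation}

After passing to a subsequence, $\eta_n(m_n)$ and $\eta_n(ym_n)$ converge to
elements $\nu_0$ and $\nu_1$ of $\Lambda$. Recall that $g_n\in\CR$. We apply
$\eta_n$ and $\eta_n\circ y$ to (\ref{main}), and pass to the limit:
$$p^cgPL_A=\Delta_A\nu_0,\qquad 0=\Delta_A\nu_1 .$$
So $\nu_1=0$. At $A$ we have $y\lambda\equiv d(1-y)\bmod(y-1)^2$. Applying $\eta_n$
to (\ref{improved}) therefore gives
$$p^cgP(0)L_A^\imp=d\,(\nu_0(0)-\nu_1(0))=d\,\nu_0(0).$$
By Proposition \ref{det}(3) we conclude that
$$p^cgP(s)L_A(s)=d\,\nu_0(0)\,\CL(A)s^2+O(s^3)
=p^cgP(0)\,\CL(A)L_A^\imp s^2+O(s^3).$$
Since $gP(0)\neq0$, this is (\ref{goal2}).
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BDJ} D. Barrera, M. Dimitrov, A. Jorza, \emph{$p$-adic $L$-functions of Hilbert cusp forms and the trivial zero conjecture}, J. Eur. Math. Soc. 24 (2022).
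\bibitem{BCGP1} G. Boxer, F. Calegari, T. Gee, V. Pilloni, \emph{Abelian surfaces over totally real fields are potentially modular}, Publ. Math. IH\'ES 134 (2021).
\bibitem{BCGP2} G. Boxer, F. Calegari, T. Gee, V. Pilloni, \emph{Modularity theorems for abelian surfaces}, arXiv:2502.20645.
\bibitem{Car} H. Carayol, \emph{Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet}, Contemp. Math. 165 (1994).
\bibitem{CG} J. Coates, R. Greenberg, \emph{Kummer theory for abelian varieties over local fields}, Invent. Math. 124 (1996).
\bibitem{Del} P. Deligne, \emph{Les constantes des \'equations fonctionnelles des fonctions $L$}, Lecture Notes in Math. 349 (1973).
\bibitem{DS} P. Deligne, J.-P. Serre, \emph{Formes modulaires de poids $1$}, Ann. Sci. \'ENS 7 (1974).
\bibitem{Gre} R. Greenberg, \emph{Trivial zeros of $p$-adic $L$-functions}, Contemp. Math. 165 (1994).
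\bibitem{GS} R. Greenberg, G. Stevens, \emph{$p$-adic $L$-functions and $p$-adic periods of modular forms}, Invent. Math. 111 (1993).
\bibitem{GOR} A. Gutierrez Terradillos, L. Omil-Pazos, \'O. Rivero, \emph{Exceptional zeros for $\GSp(4)\times\GL(2)$ and Yoshida lifts}, arXiv:2611.25278.
\bibitem{Jon} J. Jones, \emph{Iwasawa $L$-functions for multiplicative abelian varieties}, Duke Math. J. 59 (1989).
\bibitem{LR} Z. Liu, G. Rosso, \emph{Non-cuspidal Hida theory for Siegel modular forms and trivial zeros of $p$-adic $L$-functions}, Math. Ann. 378 (2020).
\bibitem{Loe} D. Loeffler, \emph{On some zeta-integrals for unramified representations of $\GSp(4)$}, arXiv:2106.16076.
\bibitem{LPSZ} D. Loeffler, V. Pilloni, C. Skinner, S. Zerbes, \emph{Higher Hida theory and $p$-adic $L$-functions for $\GSp_4$}, Duke Math. J. 170 (2021).
\bibitem{LZ1} D. Loeffler, S. Zerbes, \emph{On the Bloch--Kato conjecture for $\GSp(4)$}, arXiv:2003.05960.
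\bibitem{LZ2} D. Loeffler, S. Zerbes, \emph{On the Birch--Swinnerton-Dyer conjecture for modular abelian surfaces}, arXiv:2110.13102.
\bibitem{Man} J. Manoharmayum, \emph{A structure theorem for subgroups of $\GL_n$ over complete local Noetherian rings with large residual image}, Proc. AMS 143 (2015).
\bibitem{MR} B. Mazur, K. Rubin, \emph{Kolyvagin systems}, Mem. AMS 168 (2004).
\bibitem{MTT} B. Mazur, J. Tate, J. Teitelbaum, \emph{On $p$-adic analogues of the conjectures of Birch and Swinnerton-Dyer}, Invent. Math. 84 (1986).
\bibitem{Mok1} C. P. Mok, \emph{The exceptional zero conjecture for Hilbert modular forms}, Compos. Math. 145 (2009).
\bibitem{Mok2} C. P. Mok, \emph{Galois representations attached to automorphic forms on $\GL_2$ over CM fields}, Compos. Math. 150 (2014).
\bibitem{Nek} J. Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque 310 (2006).
\bibitem{Pil} V. Pilloni, \emph{Higher coherent cohomology and $p$-adic modular forms of singular weights}, Duke Math. J. 169 (2020).
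\bibitem{RY} M. Radziwi\l\l, L. Yang, \emph{Non-vanishing of twists of $\GL_4(\mathbf A_\Q)$ $L$-functions}, arXiv:2304.09171.
\bibitem{RS1} B. Roberts, R. Schmidt, \emph{Local newforms for $\GSp(4)$}, Lecture Notes in Math. 1918 (2007).
\bibitem{RS2} B. Roberts, R. Schmidt, \emph{Some results on Bessel functionals for $\GSp(4)$}, Doc. Math. 21 (2016).
\bibitem{Ros} G. Rosso, \emph{$\CL$-invariant for Siegel--Hilbert forms}, Doc. Math. 20 (2015).
\bibitem{Spi} M. Spiess, \emph{On special zeros of $p$-adic $L$-functions of Hilbert modular forms}, Invent. Math. 196 (2014).
\bibitem{TU} J. Tilouine, E. Urban, \emph{Several-variable $p$-adic families of Siegel--Hilbert cusp eigensystems and their Galois representations}, Ann. Sci. \'ENS 32 (1999).
\bibitem{Urb} E. Urban, \emph{Sur les repr\'esentations $p$-adiques associ\'ees aux repr\'esentations cuspidales de $\GSp_4/\Q$}, Ast\'erisque 302 (2005).
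\end{thebibliography}
\end{document}
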